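\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\mf}{\mathfrak}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}

\title{Simple Lie algebras of finite width and vector fields on curves}
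\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mathieu asked whether every simple Lie algebra of linear growth in characteristic 0 is the Lie algebra of vector fields on a smooth affine curve. We settle this for Lie algebras of finite width, meaning that each filtration given by a finite weighted generating set has quotients of bounded dimension. Over an algebraically closed field, the infinite-dimensional simple Lie algebras of finite width are exactly the Lie algebras of vector fields on smooth affine curves.

Nothing is assumed about the structure of the associated graded algebras, which may be solvable. We give a procedure for improving a filtration. Either it ends with a graded algebra containing a rigid subalgebra of Witt or loop type, or it represents the Lie algebra by formal differential operators. In both cases we recover the curve.
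\end{abstract}

\maketitle

\section*{Introduction}

We work over an algebraically closed field $\kk$ of characteristic 0. Curves are irreducible.

Finitely generated associative and Jordan algebras of linear growth satisfy polynomial identities \cite{SSW, MZ96}, and the simple ones are finite-dimensional. Lie algebras behave differently. If $X$ is a smooth affine curve, then the \emph{Krichever--Novikov algebra} $\Vect(X) = \Der(\kk[X])$ is simple \cite{Jordan}, finitely generated \cite{MatWN}, and of linear growth. Mathieu's classification of simple $\ZZ$-graded Lie algebras \cite{Mat92} yields no further graded examples, but little is known without a grading.

Giving positive integer weights to a finite generating set of a Lie algebra $L$ defines a filtration $F_1 \subseteq F_2 \subseteq \cdots$ of $L$, which we call \emph{finitely generated}. Linear growth means that $\dim F_n = O(n)$ for one, and hence every, such filtration. In \cite{Mat26}, Mathieu asks whether an infinite-dimensional simple Lie algebra of linear growth must be a Krichever--Novikov algebra. He proves this when there is a filtration such that $\gr L$ is Noetherian (all its subalgebras are finitely generated) and $\dim F_n/F_{n-1} \leq 1$ for large $n$. These assumptions force the curve to have a single point at infinity.

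We say that a finitely generated Lie algebra has \emph{finite width} if, for each of its finitely generated filtrations, the sequence $\dim F_n/F_{n-1}$ is bounded. The bound may depend on the filtration. This numerical condition characterises the Krichever--Novikov algebras.

\begin{thm}[Proposition \ref{prop:converse} and Theorem \ref{thm:main}]\label{thm:intro main}
An infinite-dimensional simple Lie algebra has finite width if and only if it is isomorphic to $\Vect(X)$ for a smooth affine curve $X$.
\end{thm}

Linear growth says that the dimensions of the quotients $F_n/F_{n-1}$ are bounded on average. For associative algebras this implies that they are bounded, by the proof of Bergman's gap theorem \cite[Chapter 2]{KL}. We do not know whether the same holds for simple Lie algebras, so we do not answer Mathieu's question in its full generality. Over $\kk$, Theorem \ref{thm:intro main} shows that his question is equivalent to this implication.

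We also obtain a criterion involving just one filtration. Over $\kk$, it contains the theorem from \cite{Mat26} quoted above, and it allows any number of points at infinity.

\begin{thm}[Corollary \ref{cor:one filtration}]\label{thm:intro one}
Let $L$ be an infinite-dimensional simple Lie algebra with a finitely generated filtration whose quotients have bounded dimension. Suppose that some nonzero graded ideal of $\gr L$ contains no nonzero abelian graded ideal of $\gr L$, as happens when $\gr L$ is Noetherian. Then $L \cong \Vect(X)$ for a smooth affine curve $X$.
\end{thm}

The main difficulty in Theorem \ref{thm:intro main} is that $\gr L$ may be solvable even though $L$ is simple. We deal with this by repeatedly lowering the degree of the elements of an abelian ideal, in the manner of Langton's semistable reduction \cite{Langton}.

The paper is organised as follows. In Section \ref{sec:filtrations}, we use Razmyslov's Wronskian construction \cite{Razmyslov}, as is done in \cite{Mat26}, to reduce both theorems to embedding $L$ in $F\del$ for a differential field $(F,\del)$.

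Section \ref{sec:graded} is about graded algebras. We need to know that a non-solvable just infinite graded Lie algebra of finite width is of Witt or loop type. This was conjectured by Shalev and Zelmanov \cite{SZ}, and we include a proof which builds on \cite{Mat26} and on work of Mart\'inez and Zelmanov \cite{MZ97, MZ99}.

In Section \ref{sec:rigidity}, we show that a suitably placed subalgebra of $\gr L$ of either type gives the required embedding of $L$. This rests on the vanishing of certain cohomology groups. In the Witt case, the vanishing is due to Buzaglo \cite{Buzaglo} in degree 1 and to Mathieu \cite{Mat26} in general, and Mathieu uses it for the same purpose. We supply the loop case.

Section \ref{sec:improving} contains the lowering procedure. If it never reaches the situation of Section \ref{sec:rigidity}, then a renormalised limit represents $L$ by formal differential operators. Section \ref{sec:operators} treats such algebras of operators and completes the proof of Theorem \ref{thm:intro main}.

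\section{Filtrations and vector fields on curves}\label{sec:filtrations}

It will be convenient to allow filtrations with real indices.

\begin{dfn}
A \emph{degree function} on a Lie algebra $L$ is a map $\delta \colon L \to \RR \cup \{-\infty\}$ such that $\delta(0) = -\infty$ and
$$\delta(\lambda a + \mu b) \leq \max(\delta(a),\delta(b)), \qquad \delta([a,b]) \leq \delta(a) + \delta(b)$$
for $a,b \in L$ and $\lambda,\mu \in \kk$. We write $\gr_\delta L = \bigoplus_s L_{\leq s}/L_{<s}$, and call the image $\overline{a}$ of $a$ in degree $\delta(a)$ its \emph{symbol}. We say that $\delta$ is \emph{discrete} if its finite values lie in finitely many cosets of $\ZZ$. It is \emph{finitely generated} if it is the largest degree function bounded by given positive rational weights on a finite generating set.
\end{dfn}

A graded Lie algebra is said to have finite width if its homogeneous components have bounded dimension.

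\begin{lem}\label{lem:rational}
Let $\delta$ be a discrete degree function on a finitely generated Lie algebra $L$.
\begin{enumerate}
\item There is an integer-valued degree function with the same graded algebra, the same homogeneous components, and degrees of the same signs.
\item Let $H \subseteq \gr_\delta L$ be generated by finitely many homogeneous elements of positive degree. After the regrading in (1), $H$ lies in the image of $\gr_{\delta_0} L$ for a finitely generated $\delta_0 \geq \delta$. Hence $H$ has finite width if $L$ does.
\end{enumerate}
\end{lem}
\begin{proof}
On the group generated by $1$ and the values of $\delta$, choose a homomorphism $\phi$ to $\QQ$ which fixes $1$ and moves the values of $\delta$ very little. The nonzero numbers of the forms $\delta(a)$, $\delta(a) - \delta(b)$ and $\delta(a) + \delta(b) - \delta(c)$ are bounded away from $0$, so $\phi$ preserves their signs. A multiple of $\phi\delta$ then satisfies (1). For (2), lift the generators of $H$, weight them by their degrees, and add generators of $L$ with large weights.
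\end{proof}

We first dispose of the easy direction of Theorem \ref{thm:intro main}. Let $W = \Der(\kk[t,t^{-1}])$ be the Witt algebra, with basis $e_n = t^{n+1}\del_t$.

\begin{prop}\label{prop:converse}
If $X$ is a smooth affine curve, then $L = \Vect(X)$ has finite width.
\end{prop}
\begin{proof}
Let $\delta$ be defined by generators $v$ with weights $w(v)$. For each point $P$ at infinity, $\deg_P = 1 - \ord_P$ is a degree function. Put
$$\rho_P = \max_v \frac{\deg_P(v)}{w(v)} > 0, \qquad \mu = \max_P \frac{\deg_P}{\rho_P},$$
so that $\mu \leq \delta$. By Riemann--Roch, $\gr_\mu L$ agrees in large degrees with a direct sum of copies of $W_{\geq 1}$, one for each $P$. If $v$ attains $\rho_P$, then the corresponding copy is a finitely generated $\kk[\ad \overline{v}]$-module. Hence $\gr_\mu L$ is a finitely generated module over the subalgebra generated by these symbols, and $\delta \leq \mu + c$ for some $c$. The result follows since $\dim\{a \mid \mu(a) \leq s\} = s\sum_P \rho_P + O(1)$.
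\end{proof}

\begin{dfn}
A Lie algebra has \emph{rank one} if it embeds in $F\del$, where $F$ is a field containing $\kk$ and $\del$ is a $\kk$-derivation of $F$.
\end{dfn}

\emph{From now on, $L$ is an infinite-dimensional, finitely generated, simple Lie algebra of linear growth.} We will often use that
\begin{equation}\label{eq:nonlinear}
\text{every homomorphism } L \to \mf{gl}_n(R), \text{ with } R \text{ commutative, is zero.}
\end{equation}
Indeed, we may take $R$ to be finitely generated, and a nonzero homomorphism would remain nonzero modulo some ideal of $R$ of finite codimension.

\begin{prop}\label{prop:reconstruction}
If $L$ has rank one, then $L \cong \Vect(X)$ for a smooth affine curve $X$.
\end{prop}
\begin{proof}
For $a_i = f_i\del$, the operator $\sum_{\sigma \in S_3} \sgn(\sigma)\ad_{a_{\sigma 1}}\ad_{a_{\sigma 2}}\ad_{a_{\sigma 3}}$ is multiplication by $-2$ times the Wronskian of $f_1,f_2,f_3$. Let $R \subseteq F$ be the $\kk$-algebra generated by these Wronskians for $a_i \in L$. Then $RL = L$, and $L$ acts on $R$ by derivations.

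If $\del R = 0$, then Cramer's rule shows that $L$ spans a space of dimension at most 3 over $\ker \del$, contrary to \eqref{eq:nonlinear}. So choose $f \in R$ with $\del f \neq 0$ and put $\del_f = (\del f)^{-1}\del$. We have $a = a(f)\del_f \in R\del_f$ for all $a \in L$. Multiplication by a fixed element of $R$ raises word length by a bounded amount, so linear growth forces $R$ to be algebraic over $\kk(f)$.

Choose a finitely generated domain $R_0 \subseteq F$, \'etale over $\kk[f]$, which contains $v(f)$ for each generator $v$ of $L$. Then $L \subseteq R_0\del_f$, and computing the operators above with $\del_f$ gives $R \subseteq R_0$. Being a subalgebra of a one-dimensional affine domain, $R$ is finitely generated. Thus $L \subseteq R\del_f$ is a finitely generated torsion-free $R$-module.

If $\mf{b}$ is a nonzero $L$-stable ideal of $R$, then $\mf{b}L$ is an ideal of $L$. Hence $\mf{b}L = L$, and $\mf{b} = R$ by Nakayama's lemma. Since the ideal of the singular locus is stable under derivations \cite{Seidenberg}, $R$ is regular. Finally, $L = \mf{b}\Der(R)$, where $\mf{b}$ is the $L$-stable ideal generated by $L(R)$, so $L = \Der(R)$.
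\end{proof}

Cartan's classification gives one way of recognising rank one.

\begin{lem}\label{lem:Cartan}
Let $\mf{l}$ be a finitely generated Lie algebra of linear growth, with a maximal subalgebra of finite codimension which contains no nonzero ideal. Then $\mf{l}$ is finite-dimensional or embeds in $\kk[[s]]\del_s$.
\end{lem}
\begin{proof}
If $\mf{l}$ is infinite-dimensional, it is dense in a primitive Lie algebra of formal vector fields of Cartan type in $n$ variables \cite{Guillemin}. The positive part of the associated graded algebra is finitely generated, and its part of degree at most $j$ has dimension of order $j^n$. Lifting generators to $\mf{l}$ shows that $\mf{l}$ grows at least like $j^n$, so $n = 1$.
\end{proof}

\section{Graded Lie algebras of finite width}\label{sec:graded}

In this section, graded Lie algebras are graded by the positive integers. The \emph{tails} of $J$ are the ideals $J_{\geq n}$. We call $J$ \emph{just infinite} if it is infinite-dimensional and each nonzero graded ideal contains a tail. In a non-solvable just infinite algebra, two nonzero graded ideals never commute.

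\begin{dfn}
A graded Lie algebra is \emph{standard} if, up to rescaling degrees, it is isomorphic to $W_{\geq n}$ (\emph{Witt type}) or to $\bigoplus_{i \geq n} \mf{g}_{i \bmod m}t^i$ (\emph{loop type}). Here $n \geq 1$, and $\mf{g}$ is a finite-dimensional simple Lie algebra graded by $\ZZ/m\ZZ$.
\end{dfn}

Our aim is the following result.

\begin{thm}\label{thm:graded}
Let $J$ be a finitely generated, just infinite, non-solvable graded Lie algebra of finite width. Then some tail of $J$ is standard.
\end{thm}

We start with some general consequences of finite width.

\begin{lem}\label{lem:width}
Let $H$ be a finitely generated graded Lie algebra of finite width.
\begin{enumerate}
\item In a chain of graded ideals, only boundedly many factors contain an infinite-dimensional finitely generated $H$-module.
\item A locally nilpotent homogeneous derivation of positive degree is nilpotent.
\item If $H$ is infinite-dimensional, then some homogeneous element is not locally ad-nilpotent.
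\item Let $J \neq 0$ be a graded ideal such that each nonzero graded ideal of $H$ inside $J$ is non-abelian and has finite codimension in $J$. Then $J$ is finitely generated, just infinite and non-solvable.
\item If a nonzero graded ideal contains no nonzero abelian graded ideal of $H$, then it contains an ideal $J$ as in (4).
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $H$ is generated in degrees at most $e$ and that $\dim H_n \leq w$.

(1) An infinite-dimensional finitely generated graded module is nonzero in one of any $e$ consecutive large degrees. So there are at most $we$ such factors.

(2) Let $D$ be the derivation, of degree $d$, and suppose that $D^k$ kills the generators. For homogeneous $y \neq 0$, let $\ell(y)$ be maximal with $D^{\ell(y)}y \neq 0$, and call $\deg D^{\ell(y)}y$ the \emph{end} of $y$. If $\deg y > e$, then $y$ is a sum of terms $[v,y']$ with $v$ a generator, and one of them has $\ell(y') \geq \ell(y) - k$. The end of this $y'$ is at least that of $y$ minus $c = kd + e$.

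Let $\deg y$ be large, and iterate until the degree is at most $e$. We find at least $\ell(y)d/c - 1$ elements of degree at most $\deg y$ whose ends are distinct and at least $\deg y$. Powers of $D$ move them into $d$ consecutive degrees, where they are linearly independent. Thus $\ell(y)d/c - 1 \leq wd$.

(3) Mart\'inez and Zelmanov \cite{MZ99} proved that, in characteristic 0, a graded Lie algebra of finite width whose homogeneous elements are ad-nilpotent is locally nilpotent. Now apply (2).

(4) A nonzero finite-dimensional graded ideal meets the centre, so $J$ is infinite-dimensional. All terms of its derived series have finite codimension, so $J$ is finitely generated and non-solvable. Let $\mf{k}$ be maximal among graded ideals of $J$ of infinite codimension. Then $J/\mf{k}$ is just infinite and non-solvable.

Let $D = \ad_h$ with $h \in H$ homogeneous, and put $\mf{k}_n = \{y \in J \mid D^iy \in \mf{k} \text{ for } i < n\}$. The map $D^n$ identifies the $J$-module $\mf{k}_n/\mf{k}_{n+1}$ with a graded ideal $\mf{i}_n$ of $J/\mf{k}$, and the Leibniz rule gives $[\mf{i}_n,\mf{i}_m] \subseteq \mf{i}_{n+m}$. If $\mf{i}_1 \neq 0$, then every $\mf{i}_n$ contains a tail, contradicting (1) for $J$. Hence $\mf{k}$ is an ideal of $H$, so $\mf{k} = 0$.

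(5) By (1), a descending chain of ideals, each generated by a homogeneous element, cannot have infinitely many infinite-dimensional factors.
\end{proof}

For the rest of the section, $J$ is as in Theorem \ref{thm:graded}. By Lemma \ref{lem:width}(4), its tails satisfy the same hypotheses.

\begin{lem}\label{lem:no commuting}
If commuting homogeneous elements of $J$ are always proportional, then $J$ has a tail of Witt type.
\end{lem}
\begin{proof}
For $i \neq j$, the bracket $J_i \times J_j \to J_{i+j}$ has no zero divisors. Hopf's lemma on bilinear maps gives $\dim J_{i+j} \geq \dim J_i + \dim J_j - 1$ when $J_i,J_j \neq 0$. Finite width therefore forces $\dim J_i \leq 1$ for all $i$.

If $a \neq 0$ is homogeneous, then $\ad_a$ is injective in large degrees, so $J$ is a finitely generated $\kk[\ad_a]$-module. Hence graded subalgebras of $J$ are finitely generated. Passing to leading terms, we see that $J$ is Noetherian and has no nonzero finite-dimensional ideal. By \cite[Theorem B]{Mat26}, a positively graded algebra with these two properties and $\dim J_i \leq 1$ is, after rescaling, a graded subalgebra of finite codimension in $W_{\geq -1}$.
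\end{proof}

Here and later we use the following form of the Leibniz rule for a derivation $D$:
\begin{equation}\label{eq:Leibniz}
[g,D^Ny] = \sum_{j=0}^N (-1)^j\binom{N}{j}D^{N-j}[D^jg,y].
\end{equation}

\begin{lem}\label{lem:good pair}
Suppose that $J$ has two linearly independent commuting homogeneous elements. Then it has commuting homogeneous elements $a,b$ of different degrees such that $\ad_a\ad_b$ is not locally nilpotent.
\end{lem}
\begin{proof}
\textbf{Case 1:} No nonzero homogeneous element is ad-nilpotent.

Let $a,b$ be the given elements, with adjoint operators $A,B$, and let $T$ be the $A$-torsion submodule of $J$. By Lemma \ref{lem:width}(2), $J/T$ is a nonzero free $\kk[A]$-module of finite rank. If $\deg a = \deg b$, then $(B - \gamma A)y \in T$ for some $\gamma \in \kk$ and homogeneous $y \notin T$. In that case $b - \gamma a$ commutes with $A^Ny \neq 0$ for large $N$. So we may assume that $\deg a \neq \deg b$.

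Suppose that $AB$ is locally nilpotent, so that $B^kJ \subseteq T$ for some $k$. Let
$$\mf{k} = \{g \in J \mid \text{for each } y \in J, \ [g,A^Ny] = 0 \text{ for all large } N\}.$$
Fix $g,y \in J$. Any $A$-stable subalgebra containing $A^Nz$ for large $N$, for each $z \in J$, also contains $[g,A^Ny]$ for large $N$. To see this, replace $y$ by some $A^iy$ and apply \eqref{eq:Leibniz}, treating bounded and large $j$ separately. Applied to the largest $A$-stable subspace of the centraliser of an element of $\mf{k}$, this shows that $\mf{k}$ is a graded ideal.

Since $B^kA^Nz = 0$ for large $N$, the same expansion gives $B^{2k}[g,A^Ny] = 0$ for large $N$. Expanding the adjoint operator of $B^{3k}g$, we deduce that $B^{3k}J \subseteq \mf{k}$. Thus $\mf{k}$ contains a tail. This tail is finitely generated, so it centralises some nonzero $A^Ny$. Its centraliser is then a nonzero graded ideal, a contradiction.

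\textbf{Case 2:} Some nonzero homogeneous element is ad-nilpotent.

Kostrikin's descent lemma \cite{Kostrikin} states that if $\ad_c^n = 0$ with $n \geq 4$, then every element of $\ad_c^{n-1}J$ is ad-nilpotent of index at most $n - 1$. So there is a homogeneous $a \neq 0$ such that $A = \ad_a$ satisfies $A^3 = 0$.

The elements $c$ with $\ad_c^2 = 0$ generate a locally nilpotent ideal \cite{Grishkov}. It is stable under automorphisms, hence graded, and it cannot contain a tail. So $J$ is nondegenerate. Taking leading terms shows that $J$ is also prime. Therefore $\mathcal{J} = J/\ker A^2$, with product $y \circ z = [[y,a],z]$, is a nonzero prime nondegenerate Jordan algebra \cite{FGG, GG}. Giving $y$ the degree $\deg y + \deg a$ makes it positively graded of finite width. By the description of such Jordan algebras in \cite{MZ97}, $\mathcal{J}$ lies between a twisted loop algebra of a finite-dimensional simple Jordan algebra and one of its tails. We only use that its centre is nonzero.

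Let $b \in J$ represent a high power of a nonzero homogeneous central element. Multiplication by that central element is injective, and hence bijective in large degrees. Put $b' = [[b,a],b]$, $h = Ab$ and $h' = Ab'$. Using $A^3 = 0$, we compute that $A^2J$ is abelian and that
$$[Ay,A^2z] = A^2(y \circ z), \qquad 3[h,h'] = A^2[b,b'].$$
By our choice of $b$, there is a homogeneous $c \in A^2J$ with $[h,c] = [h,h']$. Then $h$ and $h' - c$ commute and have different degrees. They act on $A^2J \cong \mathcal{J}$ as multiplication by $b$ and by $b \circ b$, both of which are injective.
\end{proof}

As in Burchnall--Chaundy theory, such a pair has a spectral curve. We use this curve to find a subalgebra of finite codimension.

\begin{lem}\label{lem:finite rank}
Given $a,b$ as in Lemma \ref{lem:good pair}, $J$ has a subalgebra of finite codimension which contains no tail.
\end{lem}
\begin{proof}
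Let the graded polynomial ring $R = \kk[A,B]$ act through $\ad_a$ and $\ad_b$. By finite width, there is a constant $c$ such that each homogeneous element of $J$ is killed by a nonzero homogeneous polynomial of degree at most $c$.

Let $J^0$ be the subalgebra of elements killed by a power of $(A,B)$. The module $J/J^0$ embeds in the sum of the quotients of $J$ by its $A$-torsion and its $B$-torsion, so it is finitely generated. Write $J = P + J^0$, where $P$ is a finitely generated graded submodule, killed by a homogeneous $f \neq 0$. The support of $J/J^0$ contains a point $p = (p_1,p_2)$ with $p_1p_2 \neq 0$. Choose a nonzero functional $\lambda$ vanishing on $J^0 + \mf{m}_pJ$, and put $\omega(y,z) = \lambda([y,z])$. Then
$$\omega(gy,z) = \omega(y,g^*z) \quad \text{for } g \in R, \text{ where } g^*(s) = g(p - s).$$

If $g \neq 0$ is homogeneous, then $V(f)$ and $V(g^*)$ have no common component. Such a component would be stable under the grading action $s \mapsto t \cdot s$ of $\kk^*$ and under $s \mapsto p + t \cdot (s - p)$. It would then be stable under translation by all the vectors $p - t \cdot p$, and these span $\kk^2$ because $\deg a \neq \deg b$.

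In particular, $\omega$ has finite rank on $P \times P$. For homogeneous $y \in J^0$, the functional $\omega(y,-)$ on $P$ is killed by $f$, by some $g^*$ with $\deg g \leq c$, and by a power of $\mf{m}_p$. By B\'ezout's theorem, this power can be chosen independently of $y$. So $\omega$ has finite rank on $J^0 \times P$, and it vanishes on $J^0 \times J^0$. Hence the radical of $\omega$ is a subalgebra of finite codimension.

If this radical contained $J_{\geq n}$, then $\lambda$ would vanish on $[J_{\geq n},J]$, and thus on a tail. This is impossible, as $\lambda(A^Ny) = p_1^N\lambda(y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graded}]
By the last three lemmas, we may assume that there is a subalgebra $\mf{m}$ of finite codimension which is maximal subject to containing no tail. Let $J'$ be a minimal subalgebra properly containing $\mf{m}$, so that $J' \supseteq I = J_{\geq n}$ for some $n$. Let $\mf{c}$ be the largest ideal of $J'$ inside $\mf{m}$.

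If $J'/\mf{c}$ is infinite-dimensional, then taking leading terms shows that $\mf{c} \cap I = 0$. By Lemma \ref{lem:Cartan}, $I$ embeds in $\kk[[s]]\del_s$, so Lemma \ref{lem:no commuting} applies to $I$.

Otherwise, the image of $I$ in $J'/\mf{c}$ is finite-dimensional, and it is not solvable because $\mf{c}$ contains no tail. We get a surjection $\phi \colon I \to \mf{g}$ onto a simple algebra. The graded map $I \to \mf{g}[t]$, $y \mapsto \phi(y)t^{\deg y}$, is injective since $I$ is just infinite. The operators $\ad\phi(y)$ generate $\End(\mf{g})$. Evaluating a multilinear central polynomial on products of homogeneous ones shows that $t^dI \subseteq I$ for some $d > 0$. Thus $\mf{g}_i = \phi(I_i)$ is eventually periodic, say with minimal period $m$.

It remains to see that the external direct sum $\widetilde{\mf{g}} = \bigoplus_{i \in \ZZ/m\ZZ} \mf{g}_i$ maps isomorphically onto $\mf{g}$. Evaluation at the $m$-th roots of unity makes $\widetilde{\mf{g}}$ a subdirect product of copies of $\mf{g}$. It is therefore semisimple, and these roots of unity permute its simple factors transitively. If there were several factors, then the centroid would contain an invertible homogeneous element of degree $j \not\equiv 0$. This would give $\mf{g}_i = \mf{g}_{i+j}$ for all $i$, contrary to the minimality of $m$.
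\end{proof}

\section{Rigidity of Witt and loop algebras}\label{sec:rigidity}

We now pass from a graded algebra back to $L$.

\begin{thm}\label{thm:lifting}
Let $\delta$ be a discrete degree function on $L$, and let $I$ be a standard graded subalgebra of $G = \gr_\delta L$. Suppose that each element of $G$ maps some tail of $I$ into $I$. Then $L$ has rank one.
\end{thm}

We embed a standard algebra $I$ in a Lie algebra $\mf{t}$. In Witt type, $\mf{t} = W$. In loop type, $\mf{t} = \kk[[s]]\del_s \ltimes \mf{g}[[s]]$, where $t = 1 + s$.

\begin{prop}\label{prop:vanishing}
If $I$ is standard, then $H^j(I;\mf{t}) = 0$ for $j \leq 2$.
\end{prop}
\begin{proof}
By \cite[Theorem A]{Mat26}, $H^*(W_{\geq n};W) = 0$ for all $n \geq 1$; the vanishing of $H^1$ was shown in \cite{Buzaglo}. So assume that $I$ has loop type. By passing to the inverse limit, it suffices to treat the coefficient modules $N = \mf{t}/s^n\mf{t}$. Bracketing with $\mf{g}$ and $s\mf{g}$ shows that $N^I = 0$.

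Put $u = t^m$ and $q = u(u - 1)$. Then $I$ is a Lie algebra over $\kk[u]$, free of finite rank, and it is an \'etale form of $\mf{g}$ away from $u = 0$. For $f = (u - 1)^{n+1}$, the ideal $fI$ kills $N$.

We claim that every class of degree at most 2 comes from $I/q^lI$ for some $l$. A 1-cocycle vanishes on $[fI,fI]$, which contains some $q^lI$. Now let $c$ be a 2-cocycle. The algebra $I$ acts $\kk[u_1,u_2]$-linearly on $P = (u_1 - u_2)(fI \otimes fI)$. Since the bracket vanishes on $P$, the cocycle identity says that $c \colon P \to N$ is $I$-equivariant. In particular, $c$ kills $fI \cdot P$. Writing $f_i = f(u_i)$, we have
$$f_1f_2\,y = (f_1 + f_2)(fy) - (f^2y)$$
as operators on $P$, for each $y \in I$. Hence $c(f_1f_2P) \subseteq N^I = 0$. In other words, the restriction of $c$ to $I' = f^2I$ factors through $\bigwedge^2_{\kk[u]}I'$.

By Whitehead's lemma, the second homology of $I'$ over $\kk[u]$ is killed by a power of $q$. For $I'' = q^lI'$ with $l$ large, the restriction of $c$ to $I''$ therefore factors through the bracket. Subtracting a coboundary, we may assume that this restriction is zero. The cocycle identity now gives $c(I,[I'',I'']) = 0$, which proves the claim.

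We have $I/q^lI = \mf{q} \oplus \mf{g}[s]/(s^l)$, where $\mf{q}$ acts trivially on $N$. By the K\"unneth formula, it is enough to show that the continuous cohomology $H^j_c(\mf{g}[[s]];N)$ vanishes for $j \leq 2$. In these degrees, it equals $H^j_c(s\mf{g}[[s]];N)^{\mf{g}}$.

By \cite{GL}, $H_1(s\mf{g}[s]) = \mf{g}$, while $H_2(s\mf{g}[s])$ has no trivial or adjoint summand. Its highest weights are twice the highest root minus a simple root, or twice the highest root when $\mf{g} = \mf{sl}_2$. Thus the cohomology in degrees $0,1,2$ has dimensions $1,0,0$ for the module $\kk$, and $0,1,0$ for the module $\mf{g}$. Consider
$$0 \to \mf{g}[s]/(s^n) \to N \to \kk^n \to 0.$$
We immediately get $H^2 = 0$. The connecting map from $\kk^n$ is injective because $N^I = 0$, and its target has dimension at most $n$. So $H^1 = 0$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lifting}]
Proposition \ref{prop:vanishing} applies to every tail of $I$. For $g \in G$, the map $\ad_g$ is a 1-cocycle from a tail to $\mf{t}$, so it equals $\ad_{\phi(g)}$ there for a unique $\phi(g) \in \mf{t}$. By uniqueness, $\phi \colon G \to \mf{t}$ is a homomorphism extending the inclusion of $I$.

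Next, we show that $H^2(G;\mf{t}) = 0$. Up to a coboundary, a 2-cocycle $c$ vanishes on $I \times I$. For each $g$, the map $c(g,-)$ is then a 1-cocycle on a tail, so it is the coboundary of a unique element of $\mf{t}$, depending linearly on $g$. After subtracting a second coboundary, each $c(g,-)$ vanishes on a tail. The cocycle identity now shows that $c(g,g')$ commutes with a tail, so $c = 0$.

By Lemma \ref{lem:rational}, we may assume that $\delta$ is integer-valued. Let $\mathcal{R} = \bigoplus_n L_{\leq n}\eps^n$ be the Rees algebra, so that $\mathcal{R}/\eps\mathcal{R} = G$. The obstructions to lifting $\phi$ modulo successive powers of $\eps$ lie in $H^2(G;\mf{t})$. We obtain a $\kk[\eps]$-linear homomorphism $\mathcal{R} \to \mf{t}[[\eps]]$, and hence a nonzero homomorphism $L \to \mf{t}((\eps))$, which is injective. In Witt type, this finishes the proof. In loop type, the projection of $L$ to $\kk[[s]]((\eps))\del_s$ is nonzero by \eqref{eq:nonlinear}, so it is injective too.
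\end{proof}

\begin{cor}\label{cor:one filtration}
Theorem \ref{thm:intro one} holds.
\end{cor}
\begin{proof}
By Lemma \ref{lem:width} and Theorem \ref{thm:graded}, $\gr L$ has a standard ideal. Apply Theorem \ref{thm:lifting} and Proposition \ref{prop:reconstruction}. If $\gr L$ is Noetherian, then its abelian ideals lie in a single finite-dimensional ideal, so a sufficiently deep tail satisfies the hypothesis.
\end{proof}

\section{Improving a filtration}\label{sec:improving}

\emph{For the rest of the paper, $L$ has finite width.} Let $K = \kk((z^{-1}))$. Let $\cD$ be the algebra of series $\sum_{s \leq s_0} z^sP_s(\nu)$ with $P_s \in \kk[\nu]$, where $\nu = z\del_z$. This section is devoted to the following result.

\begin{prop}\label{prop:alternative}
Suppose that $L$ does not have rank one. Then:
\begin{enumerate}
\item Let $\delta$ be a discrete degree function, and let $H \subseteq \gr_\delta L$ be generated by finitely many homogeneous elements of positive degree. Every nonzero graded quotient of $H$ has a nonzero abelian graded ideal.
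\item For some $r$, there is an embedding $L \to M_r(\cD)$ whose image contains the scalar matrix $z$.
\end{enumerate}
\end{prop}

Fix a finitely generated degree function $\delta_0$ and an element $x \in L$ whose symbol is not locally ad-nilpotent. Such an $x$ exists by Lemma \ref{lem:width}(3). Rescale so that $\delta_0(x) = 1$, and put $D = \ad_x$.

By a \emph{seminorm} we mean a function $\beta \colon L \to \RR \cup \{-\infty\}$, bounded above by $\delta_0$ plus a constant, such that
$$\beta(\lambda a + \mu b) \leq \max(\beta(a),\beta(b)), \qquad \beta(Da) = \beta(a) + 1.$$
An example is $\beta_0(a) = \lim_n(\delta_0(D^na) - n)$, which is not identically $-\infty$.

Let $z$ act on $L$ as $D$, and let $L_\beta$ be the separated completion of $L[z^{-1}]$ with respect to $\beta$. This is a normed $K$-vector space. It is finite-dimensional, since it is a quotient of $L_{\beta_0}$ and $\gr_{\delta_0}L$ has finite width. As $K$ is complete and discretely valued, there are $y_1,\ldots,y_r \in L$ forming an \emph{orthogonal basis} of $L_\beta$, that is,
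$$\beta\Bigl(\sum f_ly_l\Bigr) = \max_l(\deg f_l + \beta(y_l)) \quad \text{for } f_l \in K.$$

\begin{dfn}
For a seminorm $\beta$, let $\alpha(a)$ be the infimum of the $s \in \RR$ such that
$$\limsup_n(\beta([a,D^ny]) - n) \leq s + \beta(y) \quad \text{for all } y \in L.$$
We call $\beta$ \emph{admissible} if $\beta \not\equiv -\infty$ and, for all $a,b,c \in L$, we have $\alpha(a) < \infty$ and
\begin{align}
\limsup_{i,j \to \infty}\bigl(\beta([D^ia,D^jb]) - i - j\bigr) &\leq \beta(a) + \beta(b), \label{eq:A1}\\
\limsup_{i,j,k \to \infty}\bigl(\beta([[D^ia,D^jb],D^kc]) - i - j - k\bigr) &\leq \beta(a) + \beta(b) + \beta(c). \label{eq:A2}
\end{align}
We then put $\theta_\beta = \max(\alpha,\beta)$.
\end{dfn}

In the estimates below, a bound of the form $-\infty + \eps$ stands for an arbitrarily negative real number.

\begin{lem}\label{lem:theta}
Let $\beta$ be admissible. Then $\theta = \theta_\beta$ is a discrete degree function, $\theta(x) = 1$, and
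\begin{equation}\label{eq:deep}
\lim_n(\theta(D^na) - n) = \beta(a) \quad \text{for all } a \in L.
\end{equation}
If $g \neq 0$ is a homogeneous $D$-torsion element of $\gr_\theta L$, then there is a homogeneous $y$ such that $[g,D^ny]$ is not torsion for infinitely many $n$.
\end{lem}
\begin{proof}
Approximating elements of $L$ by combinations of an orthogonal basis, and using $\alpha(a) < \infty$ to control the error, we get
\begin{equation}\label{eq:alpha}
\alpha(a) = \max_l \limsup_n\bigl(\beta([a,D^ny_l]) - n - \beta(y_l)\bigr).
\end{equation}
Hence $\theta$ is discrete, and \eqref{eq:A1} gives \eqref{eq:deep}. Clearly $\theta(x) = 1$ and $\alpha(Da) \leq \alpha(a) + 1$.

Expand $D^N[a,c] = \sum_i \binom{N}{i}[D^ia,D^{N-i}c]$ for large $N$. We estimate the terms with $i$ or $N - i$ bounded using $\alpha$, and the others using \eqref{eq:A1}. This gives
\begin{equation}\label{eq:beta bracket}
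\beta([a,c]) \leq \theta(a) + \theta(c).
\end{equation}

We claim that
\begin{equation}\label{eq:theta bracket}
\limsup_N(\theta([b,D^Ny]) - N) \leq \theta(b) + \beta(y).
\end{equation}
Let $\eps > 0$. We may replace $y$ by some $D^my$. By \eqref{eq:deep}, \eqref{eq:A2} and \eqref{eq:alpha}, we can thus assume that $\theta(y) \leq \beta(y) + \eps$ and that, for some $j_0$,
$$\alpha([D^jb,y]) \leq j + \beta(b) + \beta(y) + \eps \quad \text{for all } j > j_0.$$
Together with \eqref{eq:beta bracket}, this bounds the terms of \eqref{eq:Leibniz} with $j > j_0$. The finitely many remaining terms are bounded by \eqref{eq:deep} and \eqref{eq:beta bracket}. The claim follows.

Now write $[[a,b],D^Ny] = [a,[b,D^Ny]] - [b,[a,D^Ny]]$. By \eqref{eq:beta bracket} and \eqref{eq:theta bracket}, we get $\alpha([a,b]) \leq \theta(a) + \theta(b)$. So $\theta$ is a degree function. Finally, if $\overline{a}$ is torsion, then $\beta(a) < \theta(a) = \alpha(a)$, and the last assertion follows from \eqref{eq:alpha}.
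\end{proof}

Let $\cC$ be the set of admissible $\beta$ with $\theta_\beta \leq \delta_0$. It contains $\beta_0$. Directly from the definitions, the infimum of a chain in $\cC$ either belongs to $\cC$ or is identically $-\infty$.

For $\beta \in \cC$, put $G = \gr_{\theta_\beta}L$. Choose a graded free $\kk[D]$-submodule $P \subseteq G$ of finite rank, in positive degrees, such that $G/P$ is $D$-torsion. Let $E$ be the subalgebra generated by $P$ and the image of $\gr_{\delta_0}L$. It contains $\overline{x}$, so it is finitely generated. It has finite width by Lemma \ref{lem:rational}.

\begin{lem}\label{lem:semiprime}
If $E$ has no nonzero abelian graded ideal, then $L$ has rank one.
\end{lem}
\begin{proof}
By Lemma \ref{lem:width} and Theorem \ref{thm:graded}, $E$ has a standard ideal $I$. The derivation $D$ is not locally nilpotent on $I$, by the last assertion of Lemma \ref{lem:theta}. Let $I(N)$ be the subalgebra generated by $D^N(P \cap I)$.

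We claim that $I(N)$ contains a tail of $I$. By Proposition \ref{prop:vanishing}, $D$ acts on $I$ as an element of $\mf{t}$. By homogeneity, this element has the form $\gamma t^{d+1}\del_t + yt^d$, where $y \in \mf{g}$ in loop type and $y = 0$ in Witt type. If $\gamma \neq 0$, then $D$ is injective in large degrees, so $D^N(P \cap I)$ already contains a tail. If $\gamma = 0$, then it contains a tail of $I \cap \mf{g}^1[t]$, where $\mf{g}^1 \neq 0$ is the Fitting component on which $\ad_y$ is invertible. The claim follows, since $\mf{g}^1 + [\mf{g}^1,\mf{g}^1]$ is an ideal and hence equals $\mf{g}$.

Let $g \in G$ and $y \in P$. For large $N$, every term of \eqref{eq:Leibniz} lies in $E$: we have $D^jg \in P$ for large $j$, and the remaining terms lie in $P$. Hence $[g,I(N)] \subseteq E$ for large $N$, and so $g$ maps $[I(N),I(N)]$ into $[E,I] \subseteq I$. Since $[I(N),I(N)]$ contains a tail, Theorem \ref{thm:lifting} applies.
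\end{proof}

When there is an abelian ideal, we can lower it.

\begin{lem}\label{lem:lowering}
Let $\mf{a}$ be a nonzero abelian graded ideal of $E$. There exists $\beta' \in \cC$ with $\beta' \leq \beta$ and $\beta' \neq \beta$, such that $\beta'(w) < \beta(w)$ only if the symbol of $D^Nw$ lies in $\mf{a}$ for large $N$.
\end{lem}
\begin{proof}
Write $\theta = \theta_\beta$. Choose an orthogonal basis $y_1,\ldots,y_r$ with $\theta(y_l) = \beta(y_l)$ and $\overline{y}_l \in E$, such that $\overline{y}_1,\ldots,\overline{y}_s$ lie in $\mf{a}$ and span $\mf{a}[D^{-1}]$. We have $s \geq 1$ by Lemma \ref{lem:theta}. Define $\beta'$ by keeping this basis orthogonal and lowering the values of $y_1,\ldots,y_s$ by $\eps$. Here $3\eps$ is smaller than every positive signed sum of at most four values of $\theta$ and $\delta_0$. The description of where $\beta' < \beta$ is then immediate.

Let $w$ be a bracket of at most three elements, each of which is either some $D^ny_l$, with weight $n + \beta(y_l)$, or an element $v \in L$, with weight $\delta_0(v)$. Let $\sigma$ be the total weight, and let $j$ be the number of factors $D^ny_l$ with $l \leq s$. Then
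\begin{equation}\label{eq:lowered}
\beta'(w) \leq \sigma - j\eps.
\end{equation}
This is clear if $\beta(w) < \sigma$. Otherwise, $\overline{w}$ is the bracket of the corresponding symbols in $E$. Since $\mf{a}$ is an abelian ideal, we have $j \leq 1$, and $\overline{w} \in \mf{a}$ if $j = 1$. This proves \eqref{eq:lowered}.

Given $a \in L$ and $M > 0$, \eqref{eq:deep} allows us to write $D^ia$, for all large $i$, as a combination of the $D^ny_l$ plus an error with $\theta \leq i - M$. Hence \eqref{eq:lowered} implies \eqref{eq:A1} and \eqref{eq:A2} for $\beta'$. The function $\alpha'$ attached to $\beta'$ is at most $\alpha + \eps$, so $\beta'$ is admissible. Finally, \eqref{eq:alpha} and \eqref{eq:lowered} give $\alpha' \leq \delta_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:alternative}(1)]
Suppose that a nonzero graded quotient $\overline{H}$ has no nonzero abelian graded ideal. By Lemma \ref{lem:rational}, we may assume that $\delta = \delta_0$ is finitely generated. Lemma \ref{lem:width} gives a finitely generated, just infinite, non-solvable ideal $J$ of $\overline{H}$. We choose $x$ so that its symbol lies in $H$ and maps to an element of $J$ which is not locally nilpotent on $J$.

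Let $\Sigma$ be the set of $w \in L$ whose $\delta_0$-symbol lies in $H$ and maps to a non-torsion element of $J$. Then $\Sigma \neq \emptyset$, and $\beta_0 = \delta_0$ on $\Sigma$. By Zorn's lemma, there is a $\beta \in \cC$ which is minimal subject to $\beta = \delta_0$ on $\Sigma$. The natural map $\iota \colon \gr_{\delta_0}L \to E$ kills no symbol of an element of $\Sigma$.

By Lemmas \ref{lem:semiprime} and \ref{lem:lowering}, we can lower $\beta$ along an abelian ideal $\mf{a}$. Minimality forces $\iota(D^N\overline{w}) \in \mf{a}$ for some $w \in \Sigma$ and some $N$. If $\mf{b}$ is the ideal of $H$ generated by $D^N\overline{w}$, then $\iota([\mf{b},\mf{b}]) = 0$. However, the image of $[\mf{b},\mf{b}]$ in $\overline{H}$ contains a tail of $J$. So $[\mf{b},\mf{b}]$ contains the symbol of an element of $\Sigma$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:alternative}(2)]
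By Lemmas \ref{lem:semiprime} and \ref{lem:lowering}, $\cC$ has no minimal element. Some chain in $\cC$ therefore has infimum $-\infty$. Since $L_{\beta_0}$ is finite-dimensional, we can choose $\beta_1 \geq \beta_2 \geq \cdots$ in $\cC$ tending to $-\infty$. Add a constant to $\beta_i$ to get a seminorm $\gamma_i$ whose maximum on a fixed basis of $L_{\beta_0}$ is $0$. Put
$$\gamma = \inf_k \sup_{i \geq k}\gamma_i.$$
This seminorm also has maximum $0$ on the basis. We claim that, for all $a,b,y \in L$,
\begin{gather}
\limsup_n(\gamma([a,D^ny]) - n) \leq \delta_0(a) + \gamma(y), \label{eq:P1}\\
\lim_{j,m \to \infty}\ \sup_{l \geq 0}\bigl(\gamma([a,D^l[D^jb,D^my]]) - l - j - m\bigr) = -\infty. \label{eq:P2}
\end{gather}
Each $\gamma_i$ satisfies \eqref{eq:P1}. By Lemma \ref{lem:theta}, the upper limit in \eqref{eq:P2} for $\gamma_i$ is at most $\delta_0(a) + \beta_i(b) + \gamma_i(y)$, which tends to $-\infty$ with $i$. Moreover, $\sup_{i \geq k}\gamma_i$ is a uniform limit of finite maxima. Indeed, the kernels of these maxima stabilise, and a bounded increasing sequence of norms on a finite-dimensional $K$-space converges uniformly, as one sees from the induced norms on the top exterior power. The claim follows.

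Let $\pi \colon L \to L_\gamma = K^r$ be the natural map, with basis $\pi(y_1),\ldots,\pi(y_r)$. Let $a(n) \in M_r(K)$ be the matrix with columns $z^{-n}\pi([a,D^ny_l])$. This sequence is bounded by \eqref{eq:P1}, and $(Da)(n) = z(a(n) - a(n+1))$. By \eqref{eq:P2}, with $x$ in the first position and $l = 0$, its $j$-th difference tends to $0$ as $j,n \to \infty$. The coefficient of each power of $z$ in $a(n)$ is therefore eventually polynomial in $n$. So there is a unique $A_a \in M_r(\cD)$ such that
\begin{equation}\label{eq:asymptotic}
z^{-n}\bigl(\pi([a,D^ny]) - A_a\pi(D^ny)\bigr) \to 0
\end{equation}
for $y = y_1,\ldots,y_r$. By approximation and \eqref{eq:P1}, this holds for every $y \in L$.

Next, \eqref{eq:asymptotic} remains true with $[b,D^ny]$ in place of $D^ny$. To check this to a given accuracy, replace $y$ by $D^my$ with $m$ large, and expand by \eqref{eq:Leibniz}. The terms with $j$ large are negligible by \eqref{eq:P2}, and \eqref{eq:asymptotic} applies to each of the others. The Jacobi identity now gives $A_{[a,b]} = [A_a,A_b]$. Since $A_x = z$, the homomorphism $a \mapsto A_a$ is nonzero, and hence injective.
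\end{proof}

\section{Lie algebras of formal differential operators}\label{sec:operators}

It remains to show that the two conclusions of Proposition \ref{prop:alternative} themselves force rank one.

\begin{thm}\label{thm:main}
An infinite-dimensional simple Lie algebra of finite width is isomorphic to $\Vect(X)$ for a smooth affine curve $X$.
\end{thm}

In view of Proposition \ref{prop:reconstruction}, we assume throughout this section that $L$ does not have rank one. We record two consequences of Proposition \ref{prop:alternative}(1) for a graded quotient $H$ of one of the subalgebras considered there.
\begin{enumerate}
\item[(S1)] Each nonzero graded ideal $\mf{i}$ of $H$ contains a nonzero abelian graded ideal of $H$. To see this, factor out a graded ideal which is maximal subject to meeting $\mf{i}$ trivially.
\item[(S2)] A graded image of $H$ in $W_{\geq 1}$ has dimension at most 1, since larger graded subalgebras of $W_{\geq 1}$ have no nonzero abelian graded ideals.
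\end{enumerate}

Among all embeddings $L \subseteq M_r(\cD)$ containing a scalar matrix $x = z^e$ with $e \geq 1$, choose one with $r$ minimal. Then $K^r$ has no proper nonzero $L$-stable $K$-subspace, and this remains so when we adjoin a root of $z$.

A norm on $K^r$ has an orthogonal basis, with real weights $\gamma_1,\ldots,\gamma_r$. Its operator norm is a discrete degree function $\theta$ on $M_r(\cD)$, for which $z^sP(\nu)E_{ij}$ has degree $s + \gamma_i - \gamma_j$. Changing the norm changes $\theta$ by a bounded amount. Symbols act on the graded right module $\Lambda^r$ over the graded division ring $\Lambda = \kk(\nu)[z,z^{-1}]$. A graded submodule stable under $x$ has a homogeneous basis not involving $\nu$, because its reduced echelon basis is fixed by conjugation by $x$.

\begin{lem}\label{lem:factors}
Let $N$ be a composition factor of $\Lambda^r$ for the action of $(\gr_\theta L)_{>0}$. Each homogeneous element acts on $N$ either as zero or non-nilpotently. In large degrees, the homogeneous elements act as multiples of powers of one invertible homogeneous matrix $t$, which does not involve $\nu$ and has a power proportional to $x$.
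\end{lem}
\begin{proof}
Let $H$ be the image in $\End(N)$ of a finitely generated graded subalgebra which contains $x$ and acts irreducibly. Let $\mf{a} \neq 0$ be a maximal abelian graded ideal of $H$, and let $C$ be the commutative algebra it generates.

For homogeneous $c \in C$, the space $[H,c] \subseteq C$ commutes with $c$, so the generalised kernel of $c$ is $H$-stable. Hence $c$ is nilpotent or invertible. The nilradical of $C$ is stable under derivations, so its joint kernel is a nonzero $H$-stable submodule. Thus all nonzero homogeneous elements of $C$ are invertible.

If $c,c'$ have the same positive degree, then $c^{-1}c'$ has degree $0$ and commutes with $c$. Its characteristic polynomial is invariant under a nonzero shift of $\nu$, so it has an eigenvalue in $\kk$. It follows that $c' \in \kk c$. Therefore $C$ generates a graded field $\kk[t,t^{-1}]$ with $\deg t > 0$, on which $H$ acts through $W_{\geq 1}$. Let $H_1$ be the kernel of this action. It contains $x$, because $\ad_x$ is locally nilpotent on matrices which are polynomial in $\nu$.

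If $H_1 \neq \mf{a}$, then (S1) gives a graded ideal $\mf{b}$ with $\mf{a} \subsetneq \mf{b} \subseteq H_1$ and $[\mf{b},\mf{b}] \subseteq \mf{a}$. The centraliser of $t$ in $\End(N)$ has finite rank over $\kk[t,t^{-1}]$, as each of its components is the solution space of a linear difference system. Taking traces, no nonzero element of $\kk[t,t^{-1}]$ is a commutator in this centraliser. So $\mf{b}$ is abelian, a contradiction.

Thus $\mf{a} = H_1$ contains $x$ and is the centraliser of $x$ in $H$. It has codimension at most 1 by (S2). Homogeneous elements outside $\mf{a}$ are not ad-nilpotent on $\kk[t]$, so they are not nilpotent. As this holds for arbitrarily large $H$, the lemma follows.
\end{proof}

We will need two normal forms. Suppose that $a \in M_r(\cD)$ has symbol $z^n\operatorname{diag}(c_1,\ldots,c_r)$ with $n \neq 0$. On symbols, $\ad_a$ acts by
\begin{equation}\label{eq:Sylvester}
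z^sP(\nu)E_{ij} \mapsto z^{s+n}\bigl(c_iP(\nu) - c_jP(\nu + n)\bigr)E_{ij}.
\end{equation}
This is bijective on $\kk[\nu]$ if $c_i \neq c_j$, and surjective with kernel $\kk$ if $c_i = c_j \neq 0$. By successive approximation, conjugation by a matrix with symbol $1$ makes $a$ block diagonal, with one block for each value of $c_i$. If the symbol is the scalar $z^n$, we can similarly make $a$ equal to $z^n$. These conjugations preserve $\theta$ and all symbols.

\begin{lem}\label{lem:scalar}
After adjoining a root of $z$, there are a norm on $K^r$ and a number $n_0 > 0$ such that every $a \in L$ with $\theta(a) \geq n_0$ has a scalar symbol $cz^{\theta(a)}$, where $c \in \kk^*$.
\end{lem}
\begin{proof}
Let $\rho(a) = \lim_n \theta(a^n)/n$, which does not depend on the norm, and put $\sigma(a) = \max(\rho(a),1)$. For a finite subset $S \subseteq L$ containing $x$, consider
$$m = \max_{a \in S}(\theta(a) - \sigma(a)) \geq 0$$
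as a function of the norm. For a fixed orthogonal basis, $m$ is a maximum of finitely many functions $\gamma_i - \gamma_j + s - \sigma(a)$ with $s \in \ZZ$. Its minimum over the weights is attained, and is an average of at most $r$ numbers $s - \sigma(a)$. These averages form a discrete set, so some norm minimises $m$.

Suppose that the minimum is positive. The elements $a$ attaining $m$ have $\theta(a) > \rho(a)$, so their symbols are nilpotent. By Lemma \ref{lem:factors}, they act as zero on all composition factors. Take an orthogonal basis adapted to a composition series, and add $j\eps$ to the weights in the $j$-th factor. For small $\eps > 0$, this decreases $m$, a contradiction.

Thus, for each $S$, there is a norm with $\theta \leq \sigma$ on $S$. Normalise these norms to have maximum $0$ on the standard basis, and take a limit along an ultrafilter on the directed set of all $S$. The limit is a nontrivial seminorm for which each $a \in L$ has operator degree at most $\sigma(a)$. Its kernel is $L$-stable, so it is a norm.

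Every $a$ with $\theta(a) > 1$ now has a non-nilpotent symbol. Perturb the weights once more along a composition series. This preserves the degrees of these elements and makes their symbols block diagonal, while all other elements have degree less than 2. By Lemma \ref{lem:factors}, after adjoining a root of $z$ and rescaling degrees, all symbols of degree at least some $n_0$ are diagonal and free of $\nu$. In particular, there is an $\eta > 0$ such that
\begin{equation}\label{eq:loss}
\theta([a,b]) \leq \theta(a) + \theta(b) - \eta \quad \text{whenever } \theta(a),\theta(b) \geq n_0.
\end{equation}

Suppose that $\theta(a) \geq n_0$ and that $\overline{a}$ is not scalar. Conjugate $a$ to block diagonal form. If some $b \in L$ had a nonzero off-diagonal block, then \eqref{eq:Sylvester} would give $\theta(\ad_a^kb) \geq k\theta(a) - O(1)$, contradicting \eqref{eq:loss}. So $L$ commutes with a nontrivial idempotent of $M_r(\cD)$. Undoing the conjugation, this idempotent commutes with $z^e$, so it lies in $M_r(K)$. This contradicts the minimality of $r$.
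\end{proof}

We can now complete the classification.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\theta$ as in Lemma \ref{lem:scalar}. Suppose first that $\theta$ is bounded above on $L$. The map $\ad_x$ raises degrees and lowers the order in $\nu$ of each term by exactly one. Hence the terms of positive degree in elements of $L$ have bounded order, and $L_{\leq 0}$ is a proper subalgebra of finite codimension. Lemma \ref{lem:Cartan} shows that $L$ has rank one, a contradiction.

So $\theta$ is unbounded. For $n \geq n_0$, put
$$\kappa(n) = \inf\{\theta(a) + \theta(b) - \theta([a,b]) \mid a,b \in L, \ \theta(a),\theta(b) \geq n\}.$$
This function is positive and non-decreasing, and its finite values lie in a discrete set.

\vspace{2mm}
\noindent\textbf{Case 1:} $\kappa(n)$ is bounded.

Increasing $n_0$, we may assume that it is a constant $\kappa$. Then $\delta = \max(\theta - \kappa,n_0)$, defined on nonzero elements, is a discrete degree function on $L$.

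Conjugate so that some element of degree at least $n_0$ is a power of $z$. Let $b \in L$ have symbol $z^n$, with $n > n_0 + \kappa$. Its bracket with that power of $z$ loses at least $\kappa$ in degree, and has a scalar symbol if it loses exactly $\kappa$. By \eqref{eq:Sylvester},
$$b = B + nq_nz^{n-\kappa}\nu + (\text{terms of degree less than } n - \kappa),$$
where $B \in M_r(K)$ and $q_n \in \kk$. For two such elements, the commutator of the parts $B$ has trace zero, so it cannot contribute to the scalar symbol of their bracket. Writing $b_n$ for the image of $b$ in $\gr_\delta L$, we conclude that
$$[b_n,b_m] = nm(q_n - q_m)b_{n+m-\kappa}.$$

Since $\kappa$ is attained in arbitrarily large degrees, there are two non-commuting pairs among the $b_n$ with four distinct degrees. Let $H$ be the subalgebra they generate. It has a nonzero abelian graded ideal $\mf{a}$, on which $q_m$ takes a constant value $q$. Identifying $b_m \in \mf{a}$ with $t^m$, we see that $b_n$ acts on $\mf{a}$ as the vector field $n(q_n - q)e_{n-\kappa}$. Each pair contains an element with $q_n \neq q$. So $H$ has an image of dimension at least 2 in $W_{\geq 1}$, contradicting (S2).

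\vspace{2mm}
\noindent\textbf{Case 2:} $\kappa(n)$ tends to infinity.

Choose $b_j \in L$ with symbol $z^{N_j}$, where $N_j \to \infty$. Let $\phi_j \colon L \to M_r(\cD)$ be a conjugate of our embedding, as above, with $\phi_j(b_j) = z^{N_j}$. For $u,u' \in U(L)$, acting by the adjoint action, we have
\begin{equation}\label{eq:commute}
\theta([ub_j,u'b_j]) - 2N_j \to -\infty.
\end{equation}
Taking $u' = 1$, the part of $\phi_j(ub_j)z^{-N_j}$ which involves $\nu$ has degree tending to $-\infty$. For $u = v \in L$, this says that the part of $\phi_j(v)$ of order at least 2 has degree tending to $-\infty$.

Let $\kk'$ be a non-principal ultrapower of $\kk$, let $K' = \kk'((z^{-1}))$, and let $N = (N_j) \in \kk'$. Passing to the ultrapower coefficient by coefficient, we obtain an injective homomorphism
$$v \mapsto V_1(v)\nu + V_0(v), \qquad V_0(v),V_1(v) \in M_r(K'),$$
and matrices $c(u) \in M_r(K')$ represented by $\phi_j(ub_j)z^{-N_j}$. The matrices $c(u)$ commute by \eqref{eq:commute}. For $v \in L$ and $f \in K'$, we have
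$$c(v) = NV_1(v), \qquad [v,c(u)] = c(vu) - c(u)c(v), \qquad [v,f] = V_1(v)\,z\del_z(f).$$

So $L$ acts by derivations on the finite-dimensional commutative $K'$-algebra generated by the $c(u)$. In characteristic 0, it also acts on any residue field $F$ of this algebra. Since $F$ is finite over $K'$, the element $v$ acts on $F$ as the image of $V_1(v)$ times $z\del_z$. By \eqref{eq:nonlinear}, some $V_1(v)$ is nonzero. It has a scalar leading term by Lemma \ref{lem:scalar}, so it is invertible. The homomorphism $L \to F\del_z$ is therefore nonzero, and $L$ has rank one. This contradiction completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Buzaglo} L. Buzaglo, \emph{Derivations, extensions, and rigidity of subalgebras of the Witt algebra}, J. Algebra \textbf{647} (2024).

\bibitem{FGG} A. Fern\'andez L\'opez, E. Garc\'ia and M. G\'omez Lozano, \emph{The Jordan algebras of a Lie algebra}, J. Algebra \textbf{308} (2007).

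\bibitem{GG} E. Garc\'ia and M. G\'omez Lozano, \emph{An elemental characterization of strong primeness in Lie algebras}, J. Algebra \textbf{312} (2007).

\bibitem{GL} H. Garland and J. Lepowsky, \emph{Lie algebra homology and the Macdonald--Kac formulas}, Invent. Math. \textbf{34} (1976).

\bibitem{Grishkov} A. N. Grishkov, \emph{Local nilpotency of an ideal of a Lie algebra generated by an element of second order}, Sibirsk. Mat. Zh. \textbf{23} (1982).

\bibitem{Guillemin} V. Guillemin, \emph{Infinite dimensional primitive Lie algebras}, J. Differential Geom. \textbf{4} (1970).

\bibitem{Jordan} D. A. Jordan, \emph{On the ideals of a Lie algebra of derivations}, J. London Math. Soc. \textbf{33} (1986).

\bibitem{Kostrikin} A. I. Kostrikin, \emph{Around Burnside}, Springer, 1990.

\bibitem{KL} G. R. Krause and T. H. Lenagan, \emph{Growth of algebras and Gelfand--Kirillov dimension}, revised edition, Amer. Math. Soc., 2000.

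\bibitem{Langton} S. G. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. \textbf{101} (1975).

\bibitem{MZ96} C. Mart\'inez and E. Zelmanov, \emph{Jordan algebras of Gelfand--Kirillov dimension one}, J. Algebra \textbf{180} (1996).

\bibitem{MZ97} C. Mart\'inez and E. Zelmanov, \emph{Simple and prime graded Jordan algebras}, J. Algebra \textbf{194} (1997).

\bibitem{MZ99} C. Mart\'inez and E. Zelmanov, \emph{Nil algebras and unipotent groups of finite width}, Adv. Math. \textbf{147} (1999).

\bibitem{Mat92} O. Mathieu, \emph{Classification of simple graded Lie algebras of finite growth}, Invent. Math. \textbf{108} (1992).

\bibitem{MatWN} O. Mathieu, \emph{Weakly Noetherian Lie algebra and the Sierra--Walton conjecture}, arXiv:2605.18116.

\bibitem{Mat26} O. Mathieu, \emph{On simple Lie algebras of GK-dimension one}, arXiv:2612.48864.

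\bibitem{Razmyslov} Yu. P. Razmyslov, \emph{Simple Lie algebras satisfying the standard Lie identity of degree 5}, Math. USSR-Izv. \textbf{26} (1986).

\bibitem{Seidenberg} A. Seidenberg, \emph{Differential ideals in rings of finitely generated type}, Amer. J. Math. \textbf{89} (1967).

\bibitem{SZ} A. Shalev and E. Zelmanov, \emph{Narrow algebras and groups}, J. Math. Sci. \textbf{93} (1999).

\bibitem{SSW} L. W. Small, J. T. Stafford and R. B. Warfield, \emph{Affine algebras of Gelfand--Kirillov dimension one are PI}, Math. Proc. Cambridge Philos. Soc. \textbf{97} (1985).

\end{thebibliography}

\end{document}
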